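\documentclass[a4paper,11pt,twoside]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=2.6cm]{geometry}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cg}{\mathcal{G}}
\newcommand{\gs}{\mathcal{G}_{\rm sing}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\lr}[1]{\langle #1\rangle}
\newcommand{\ls}{\lesssim}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks

\title[Gross--Pitaevskii equation with point interaction]{Derivation of the Gross--Pitaevskii equation with point interaction}
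\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study $N$ repelling bosons near an attractive impurity of vanishing range, in the Gross--Pitaevskii regime. In dimension two, we prove that a condensate evolves according to the cubic Schr\"odinger equation with a point interaction, and that ground states condense on its singular standing wave. In dimension three, we prove that the impurity disappears and the limit is the usual Gross--Pitaevskii equation. The pair potential is an arbitrary nonnegative radial function of finite range, so that hard discs and hard spheres are included. The initial condensate is only required to have bounded energy per particle.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the microscopic origin of the equation
\begin{equation}\label{GP}
i\partial_t u=-\Delta_\alpha u+\kappa|u|^2u\qquad\text{in }\R\times\R^d,
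\end{equation}
where $d=2,3$, $\kappa>0$, and $-\Delta_\alpha$ is the Laplacian with a point interaction of strength $\alpha\in\R$ at the origin. We recall its definition from \cite{AGHH}. Let $\cg_\lambda$ be the Green function of $-\Delta+\lambda$, let $\gs$ be $-\frac{\log|x|}{2\pi}$ for $d=2$ and $\frac1{4\pi|x|}$ for $d=3$, and put $\xi_\lambda:=(\gs-\cg_\lambda)(0)$. Then
\begin{gather*}
D(-\Delta_\alpha)=\big\{u=\phi_\lambda+q(u)\cg_\lambda:\ \phi_\lambda\in H^2(\R^d),\ \phi_\lambda(0)=(\alpha+\xi_\lambda)q(u)\big\},\\
-\Delta_\alpha u=-\Delta\phi_\lambda-\lambda q(u)\cg_\lambda .
\end{gather*}
The form domain $H^1_\alpha(\R^d)$ consists of the functions $\phi_\lambda+q\cg_\lambda$ with $\phi_\lambda\in H^1$ and arbitrary \emph{charge} $q\in\mathbb C$. For $d=2$ there is exactly one negative eigenvalue $-\omega_\alpha$. We also allow $\alpha=\infty$, which stands for $-\Delta$.

Equations of this kind serve as models of a Bose--Einstein condensate with an impurity. Their standing waves were studied in \cite{ABCT2,ABCT3,FGI} for focusing powers and in \cite{FOR,IR} for defocusing ones. Pomponio and Watanabe \cite{PW1,PW2} treated nonlinearities of Berestycki--Lions type, and the link with isolated singularities is described in \cite{BNS}. For the Cauchy problem see \cite{CFN,FG,FGI}. These works take the equation as given, which leaves two questions. Does \eqref{GP} really describe a Bose gas with an impurity? And what happens for $d=3$, where $\cg_\lambda\notin L^3$ and the growth condition of \cite{PW1} excludes the cubic term? Our purpose is to answer both questions for repelling bosons.

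We consider the Hamiltonian
\[
H_N=\sum_{j=1}^N\big(-\Delta_j-V_N(x_j)\big)+\sum_{i<j}w_N(x_i-x_j)
\]
on symmetric functions of $N$ points of $\R^d$. On the pair potential we assume:
\begin{enumerate}[label=(w\arabic*)]
\item $w_N:\R^d\to[0,\infty]$ is measurable and radial, and vanishes for $|x|>r_N$, where $N^{2/3}r_N\to0$;
\item its scattering length $a_N$, defined in \eqref{scat}, satisfies $4\pi N/\log(1/a_N)\to\kappa$ if $d=2$, and $8\pi Na_N\to\kappa$ if $d=3$.
\end{enumerate}
This is the Gross--Pitaevskii regime. Examples are $e^{2N}w(e^Nx)$ for $d=2$ and $N^2w(Nx)$ for $d=3$, where $w$ may be a hard core. On the impurity we assume $V_N=0$ if $\alpha=\infty$, and otherwise:
\begin{enumerate}[label=(V\arabic*)]
\item $V_N\ge0$ is bounded and radial, and vanishes for $|x|>\varepsilon_N$, where $\varepsilon_N\to0$;
\item the equation $-\Delta y=V_Ny$ has a regular radial solution which is positive for $|x|\le\varepsilon_N$ and equals $\gs+\alpha$ for $|x|\ge\varepsilon_N$.
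\end{enumerate}
Thus the impurity has a fixed scattering length and no deep bound state. A square well of suitable depth is an example. No relation between $\varepsilon_N$ and $r_N$ is needed.

Let $\fh_N$ be the quadratic form of $H_N$. It is closed on the space $\cQ_N$ of symmetric $H^1$ functions with finite interaction energy, and $H_N$ is the associated self-adjoint operator in the $L^2$-closure of $\cQ_N$. For normalized $\Psi$, we denote by $\gamma^{(k)}_\Psi$ the $k$-particle reduced density matrix, of trace one. A sequence of normalized $\Psi_{N,0}\in\cQ_N$ is called a \emph{finite energy condensate with profile} $u_0\in L^2$, $\|u_0\|_2=1$, if
\[
\sup_N N^{-1}\fh_N(\Psi_{N,0})<\infty\qquad\text{and}\qquad \lr{u_0,\gamma^{(1)}_{\Psi_{N,0}}u_0}\to1 .
\]
We put $\Psi_N(t):=e^{-itH_N}\Psi_{N,0}$. The assumptions above are in force throughout.

\begin{theorem}\label{th2}
Let $d=2$, and let $(\Psi_{N,0})$ be a finite energy condensate with profile $u_0$. Then $u_0\in H^1_\alpha(\R^2)$. If $u\in C(\R,H^1_\alpha)$ is the solution of \eqref{GP} with $u(0)=u_0$, then for all $k\ge1$ and $T>0$,
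\begin{equation}\label{conv}
\lim_{N\to\infty}\ \sup_{|t|\le T}\ \operatorname{Tr}\Big|\gamma^{(k)}_{\Psi_N(t)}-|u(t)^{\otimes k}\rangle\langle u(t)^{\otimes k}|\Big|=0 .
\end{equation}
\end{theorem}

\begin{theorem}\label{th3}
Let $d=3$, and let $(\Psi_{N,0})$ be a finite energy condensate with profile $u_0$. Then, for every value of $\alpha$, we have $u_0\in H^1(\R^3)$, and \eqref{conv} holds for the solution $u\in C(\R,H^1)$ of
\begin{equation}\label{GP0}
i\partial_tu=-\Delta u+\kappa|u|^2u,\qquad u(0)=u_0 .
\end{equation}
\end{theorem}

Every normalized element of $H^1_\alpha(\R^2)$ or $H^1(\R^3)$ is such a profile; see Proposition \ref{trial}. So in three dimensions a single particle feels the point interaction, but the repulsion forbids a condensate from carrying a charge.

\begin{remark}
To our knowledge, both theorems are new even without the impurity. Equation \eqref{GP0} was derived in three dimensions by Erd\H os, Schlein and Yau \cite{ESY1,ESY2}, and later with rates in \cite{BOS,BS,Pi}. These works need a bounded or integrable pair potential and do not cover hard spheres. In two dimensions, Jeblick, Leopold and Pickl \cite{JLP} treat bounded potentials and more regular profiles, and assume that the energy per particle converges to the Gross--Pitaevskii energy. We know of no earlier derivation of \eqref{GP} with $\alpha<\infty$. A one-dimensional equation with a nonlinear point interaction is derived in \cite{AL}.
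\end{remark}

Our last result concerns the stationary equation. We put
\[
\cE(v):=\lr{v,-\Delta_\alpha v}+\frac\kappa2\|v\|_4^4 .
\]

\begin{theorem}\label{thgs}
Let $d=2$ and $\alpha\in\R$. Up to a phase, $\cE$ has a unique minimizer $Q>0$ on $\{v\in H^1_\alpha:\|v\|_2=1\}$. It has positive charge and solves
\begin{equation}\label{stat}
-\Delta_\alpha Q+\omega Q+\kappa Q^3=0
\end{equation}
with $0<\omega<\omega_\alpha$. Moreover $N^{-1}\inf\sigma(H_N)\to\cE(Q)<0$. If $\Psi_N\in\cQ_N$ are normalized and $N^{-1}\fh_N(\Psi_N)\to\cE(Q)$, then $\gamma^{(k)}_{\Psi_N}\to|Q^{\otimes k}\rangle\langle Q^{\otimes k}|$ in trace norm for every $k$.
\end{theorem}

This is the counterpart of the theorems of Lieb, Seiringer and Yngvason \cite{LS,LSSY} for a gas that is held together by the impurity alone. We point out two limits of our results: they give no rate of convergence, and they do not cover attractive pair forces, which would lead to the focusing equations of \cite{PW1}.

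Let us describe the method. We multiply the annihilation operator by a product of two-body scattering solutions, truncated at a small radius $R$. Such Jastrow factors are classical in upper bounds for the energy \cite{LSSY}, and two-body corrections of observables are central in \cite{ESY1,JLP,Pi}. Here we keep $R$ \emph{independent of $N$}, and we compare the commutator with $H_N$, in weak form, with a sum of two-body problems. The error is a positive power of $R$ times the first-order energy norms (Proposition \ref{comm}). Neither a second moment of the energy nor a norm of $w_N$ enters. Letting $N\to\infty$ and then $R\to0$, we obtain a continuity equation for the de Finetti measures. The use of these measures and of the superposition principle follows \cite{ALR,AN}; see also \cite{CHPS}.

Section \ref{se:fs} collects the tools, and Section \ref{se:B} proves the commutator estimate. Theorems \ref{th2} and \ref{th3} are proved in Section \ref{se:dyn}, and Theorem \ref{thgs} in Section \ref{se:gs}.

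\section{Functional setting}\label{se:fs}

Scalar products are antilinear in the first entry, $\|\cdot\|$ is the $L^2$ or operator norm, and $N$ is always large.

We start with the impurity. Fix a smooth radial function $\theta\ge1$ on $\R^d\setminus\{0\}$, equal to $\gs+\alpha$ near the origin and to $1$ for large $|x|$. Let $\theta_N$ be the solution of (V2) for $|x|\le\varepsilon_N$, and $\theta_N=\theta$ elsewhere. If $\alpha=\infty$, take $\theta=\theta_N=1$. Near the origin $\theta_N$ is radial and superharmonic, so $r^{d-1}|\theta_N'|$ is nondecreasing there. Hence
\[
1\le\theta_N\le\theta,\qquad |b_N|\le C|x|^{1-d},\qquad\text{where } b_N:=\nabla\theta_N/\theta_N .
\]
We put
\[
Du:=\theta\nabla(u/\theta),\qquad D_Nu:=\theta_N\nabla(u/\theta_N)=\nabla u-b_Nu,\qquad W:=-\Delta\theta/\theta .
\]
Then $W\in C_c^\infty(\R^d\setminus\{0\})$, and an integration by parts gives
\begin{equation}\label{gsr}
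\int\big(|\nabla u|^2-V_N|u|^2\big)=\|D_Nu\|^2+\int W|u|^2,\qquad u\in H^1 .
\end{equation}
Let $\|u\|_*^2:=\|D_Nu\|^2+\|u\|^2$. Since $\|u/\theta_N\|_{H^1}\le\|u\|_*$ and $\theta_N\le\theta$, we have for $d=2$, uniformly in $N$ and $y$,
\begin{equation}\label{hardy2}
\|u\|_p\le C_p\|u\|_*\quad(2\le p<\infty),\qquad \int\frac{|u(x)|^2}{|x-y|^s}\,dx\le C_s\|u\|_*^2\quad(0\le s<2).
\end{equation}
We call a compact set $\Omega$ \emph{allowed} if $d=2$ or $0\notin\Omega$. For such a set, $\theta_N\to\theta$ in $L^4(\Omega)$, and Rellich's theorem shows that
\begin{equation}\label{rellich}
\{1_\Omega u:\ \|u\|_*\le1\text{ for some }N\}\quad\text{is relatively compact in }L^2 .
\end{equation}

Let $\cT:=\{\theta U:\ U\in C_c^\infty(\R^d)\text{ is constant near }0\}$. For $g=\theta U\in\cT$ we put $g_N:=\theta_NU$, and we denote by $hg\in C_c^\infty(\R^d\setminus\{0\})$ the function $-\Delta g$ computed away from the origin. Then $g_N\to g$ in $L^2$, and for large $N$,
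\begin{equation}\label{test}
D_Ng_N=\theta\nabla U,\qquad(-\Delta-V_N)g_N=hg .
\end{equation}

\begin{lemma}\label{core}
$\cT$ is a core for $-\Delta_\alpha$. Moreover $H^1_\alpha=\{v\in L^2:Dv\in L^2(\R^d\setminus\{0\})\}$, and the form of $-\Delta_\alpha$ is $\|Dv\|^2+\int W|v|^2$.
\end{lemma}

\begin{proof}
By the definition of $\xi_\lambda$, we have $\cT\subset D(-\Delta_\alpha)$ and $-\Delta_\alpha g=hg$. The restriction of $-\Delta$ to $C_c^\infty(\R^d\setminus\{0\})$ has deficiency indices $(1,1)$, and its closure has domain $\{u\in H^2:u(0)=0\}$ \cite{AGHH}. As $\cT$ contains $C_c^\infty(\R^d\setminus\{0\})$ and a function outside that domain, it is a core. The form in the statement is closed and bounded below on the indicated space. Since $Dg\in C_c^\infty(\R^d\setminus\{0\})$ for $g\in\cT$, its operator extends $-\Delta_\alpha|_{\cT}$, and hence equals $-\Delta_\alpha$.
\end{proof}

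Our test functions will belong to $\cT_2:=\cT$ if $d=2$, and to $\cT_3:=C_c^\infty(\R^3\setminus\{0\})$ if $d=3$.

We turn to the pair potential; see \cite[Appendix C]{LSSY} for the following facts. For $r>r_N$, the scattering length is defined by
\begin{equation}\label{scat}
e_N(r):=\min_{f=1\text{ on }\partial B_r}\int_{B_r}\big(2|\nabla f|^2+w_Nf^2\big)=
\begin{cases}4\pi/\log(r/a_N)&(d=2),\\ 8\pi a_N/(1-a_N/r)&(d=3).\end{cases}
\end{equation}
The minimizer $f^r$ is radial, subharmonic and takes values in $[0,1]$. We extend it by $1$ outside $B_r$. For $\xi\in H^1$ with $\int w_N|\xi|^2<\infty$, the Euler--Lagrange equation says that $\int(2\nabla f^r\cdot\nabla\xi+w_Nf^r\xi)$ is $e_N(r)$ times the mean of $\xi$ on $\partial B_r$.

Let $2r_N<R\le1$, and assume $Ne_N(R/2)\le2\kappa$. This holds for fixed $R$, and also for $R=N^{-2/3}$, when $N$ is large. We define
\begin{gather*}
f:=\frac2R\int_{R/2}^Rf^r\,dr,\qquad \delta_R(x):=\frac{2\cdot1_{\{R/2\le|x|\le R\}}}{R\,|\mathbb S^{d-1}|\,|x|^{d-1}},\qquad \rho(x):=e_N(|x|)\delta_R(x),\\
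m(x):=|x|^{1-d}1_{\{|x|\le R\}} .
\end{gather*}
Note that $\int\delta_R=1$, and that $N\rho\to\kappa\delta_R$ uniformly for fixed $R$.

\begin{lemma}\label{jas}
We have $0\le f\le1$ and $\int(2|\nabla f|^2+w_Nf^2)\le e_N(R/2)$. With $C$ independent of $N$ and $R$,
\begin{equation}\label{fb}
N|\nabla f|\le Cm,\qquad N(1-f)\le Cm^{1/2}\le CR^{1/2}m,\qquad N\rho\le CR^{-1}m .
\end{equation}
Moreover, if $\xi\in H^1$ and $\int w_N|\xi|^2<\infty$, then
\begin{equation}\label{EL}
\int\big(2\nabla f\cdot\nabla\xi+w_Nf\xi\big)=\int\rho\,\xi .
\end{equation}
\end{lemma}

\begin{proof}
By subharmonicity, $s^{d-1}(f^r)'(s)$ is nonnegative and nondecreasing on $(0,r)$, with final value $e_N(r)/(2|\mathbb S^{d-1}|)$. This gives the first bound in \eqref{fb}. The second follows by integration, and the third from the definition of $\rho$. The energy bound follows from convexity, and \eqref{EL} from averaging in $r$.
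\end{proof}

For $N/2\le n\le N$, let $H_n$, $\fh_n$, $\cQ_n$ refer to $n$ particles with the \emph{same} potentials $V_N$, $w_N$. We write $D_j$ for $D_N$ acting on $x_j$, and $w_{ij}$, $m_{ij}$, $\rho_{ij}$ for the corresponding functions of $x_i-x_j$. With $\Lambda:=1+\|W\|_\infty$, we set
\[
\|\Psi\|_E^2:=N^{-1}\fh_n(\Psi)+\Lambda\|\Psi\|^2,\qquad K_n:=N^{-1}H_n+\Lambda .
\]
By \eqref{gsr} and symmetry,
\begin{equation}\label{apriori}
\|\Psi\|^2+\|D_1\Psi\|^2+N\|w_{12}^{1/2}\Psi\|^2\le C\|\Psi\|_E^2,\qquad\Psi\in\cQ_n .
\end{equation}
For $g\in L^2$ we put $A(g)\Psi:=\int\overline{g(x_1)}\Psi\,dx_1$. Adjoints are taken between the spaces of symmetric functions.

We shall use two known theorems.

\smallskip
\noindent\emph{The weak de Finetti theorem} (\cite{AN}, \cite[Theorem 2.2]{LNR}). Suppose that $\gamma_{\Psi_N}^{(k)}$ converges weakly-$*$ in the trace class for every $k$. Then the limits are $\int|v^{\otimes k}\rangle\langle v^{\otimes k}|\,d\mu(v)$ for a unique phase invariant probability measure $\mu$ on the unit ball of $L^2(\R^d)$. We call $\mu$ the measure of $(\Psi_N)$.

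\smallskip
\noindent\emph{The superposition principle} \cite[Theorem 7.1]{AT}. Let $(\nu_t)_{0\le t\le T}$ be a weakly continuous family of probability measures on $\R^{\mathbb N}$. Suppose that $\partial_t\nu+\operatorname{div}(c\nu)=0$ against smooth cylindrical functions, where $c$ is Borel and each $c_i$ is integrable for $d\nu_t\,dt$. Then $(\nu_t)$ is the family of marginals of a probability measure carried by the integral curves of $c$.

\section{Properties of the correlated annihilation operator}\label{se:B}

Fix $g=\theta U\in\cT_d$, and put $G:=\theta1_{\supp U}$. Let $R$ be so small that the closed $2R$-neighbourhood of $\supp U$ lies in a fixed allowed set $\Omega$. Constants in $\ls$ may depend on $g$, but not on $N$ or $R$. Constants $C_R$ may also depend on $R$.

We write $f_j:=f(x_1-x_j)$ and $\nabla f_j:=(\nabla f)(x_1-x_j)$, and
\[
F:=\prod_{j=2}^nf_j,\qquad F_j:=\prod_{l\ne1,j}f_l .
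\]
Then $0\le1-F\le\sum_j(1-f_j)$. With $g_N=g_N(x_1)$, we define
\[
A:=A(g_N),\qquad B\Psi:=\int\overline{g_N}F\Psi\,dx_1,\qquad M\Psi:=\int\overline{g_N}\sum_{j\ge2}\rho_{1j}\Psi\,dx_1 .
\]
Below $\Psi\in\cQ_n$, and $\Phi\in\cQ_{n-1}$ is a function of $x_2,\dots,x_n$. Thus $B^*\Phi$ is the symmetrization of $g_NF\Phi$.

The following one-body bounds hold uniformly in $y$, with $\operatorname{dist}(y,\supp U)\le R$ in the first one:
\begin{equation}\label{one}
\int m(x-y)|u|^2\ls\|u\|_*^2,\qquad\int m(x-y)G^2\ls R^{3/4},\qquad\int G(x+y)^4|u|^2\ls\|u\|_*^2 .
\end{equation}
For $d=3$ they follow from Hardy's inequality for $u/\theta_N$, because $\theta$ is bounded on $\Omega$. For $d=2$ they follow from \eqref{hardy2} and H\"older's inequality, because $G\in L^p$ for all $p<\infty$.

Let $p_{12}:=(|\nabla f|^2+w_Nf^2)(x_1-x_2)$ and $G_1:=G(x_1)$. From \eqref{one} we obtain
\begin{align}
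\int m_{12}G_1|\Psi||\Xi|&\ls R^{3/8}\|\Psi\|_E\|\Xi\|\qquad\text{for all }\Xi=\Xi(x_2,\dots,x_n),\label{I1}\\
\int m_{12}(m_{13}+m_{23})G_1^2|\Phi|^2&\ls R^{3/4}\|\Phi\|_E^2,\label{I2}\\
\int p_{12}G_1^4|\Phi|^2&\ls N^{-1}\|\Phi\|_E^2 .\label{I3}
\end{align}
Indeed, \eqref{I1} is the Schwarz inequality combined with the first two bounds in \eqref{one}. For \eqref{I2}, apply the first bound in $x_3$ and then the second in $x_1$. For \eqref{I3}, fix $x_1-x_2$, apply the third bound, and use Lemma \ref{jas}.

\begin{lemma}\label{map}
The following properties hold.
\begin{enumerate}[label=(\roman*)]
\item $B\cQ_n\subset\cQ_{n-1}$, $B^*\cQ_{n-1}\subset\cQ_n$, $\|B\Psi\|_E\ls\|\Psi\|_E$ and $\|B^*\Phi\|_E\ls\|\Phi\|_E$.
\item $\|B-A\|\ls R^{3/8}$, $\|(B-A)\Psi\|\ls R^{7/8}\|\Psi\|_E$, and
\[
\|(B^*-A^*)\Phi\|\le\|g_N(1-F)\Phi\|\ls(R^{7/8}+N^{-1/2})\|\Phi\|_E .
\]
\item $\|M\|\le C_R$, $\|M\Psi\|\ls R^{-5/8}\|\Psi\|_E$ and $\|MB-BM\|\le C_R/N$.
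\end{enumerate}
\end{lemma}

\begin{proof}
(i) For $j\ge2$ we have $D_jB\Psi=\int\overline{g_N}(FD_j\Psi+\Psi\nabla_jF)\,dx_1$. The second term has norm $\ls N^{-1}\|\Psi\|_E$ by \eqref{fb} and \eqref{I1}. The weights $w_{jl}$ with $j,l\ge2$ commute with $B$. This proves the claims on $B$.

Next we expand $(\sum_j|\nabla f_j|)^2$, and use \eqref{I3} for the diagonal terms and \eqref{I2} for the others. This gives
\begin{equation}\label{add}
\|D_1(g_NF\Phi)\|^2+\sum_{j\ge2}\|w_{1j}^{1/2}g_NF\Phi\|^2\ls\|\Phi\|_E^2 .
\end{equation}
Also $\|D_j(g_NF\Phi)\|\ls\|\Phi\|_E$ for $j\ge2$, by \eqref{I3}. Since symmetrization does not increase $\|\cdot\|_E$, the claims on $B^*$ follow.

(ii) By \eqref{fb} and \eqref{one}, we have $\|g_N(1-f_j)\Phi\|\ls N^{-1}R^{3/8}\|\Phi\|$. Summing in $j$ gives the first bound. The second follows from \eqref{fb} and \eqref{I1} by duality. For the third, expand $(\sum_j(1-f_j))^2$. The diagonal terms contribute $\ls N^{-1}\|\Phi\|^2$, and the others contribute $\ls R\cdot R^{3/4}\|\Phi\|_E^2$ by \eqref{I2}.

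(iii) The first bound holds because $\|\rho\|_\infty\le C_R/N$. The second follows from \eqref{fb} and \eqref{I1}. Finally, $MB$ and $BM$ both integrate out two variables $x,y$. Their kernels differ by at most
\[
|g_N(x)g_N(y)|\,\|\rho\|_\infty\big(n(1-f(x-y))+1\big),
\]
whose norm in $L^2(dx\,dy)$ is at most $C_R/N$.
\end{proof}

The next estimate is the main step of the paper.

\begin{proposition}\label{comm}
For $\Psi\in\cQ_n$ and $\Phi\in\cQ_{n-1}$,
\[
\Big|\fh_n(\Psi,B^*\Phi)-\fh_{n-1}(B\Psi,\Phi)-\big\langle(A(hg)+M)\Psi,\Phi\big\rangle\Big|\ls R^{1/8}\|\Psi\|_E\|\Phi\|_E .
\]
\end{proposition}

\begin{proof}
We may assume $\|\Psi\|_E=\|\Phi\|_E=1$. By \eqref{gsr} and the Leibniz rule, the difference of the two forms equals
\begin{multline*}
\lr{D_1\Psi,(FD_Ng_N+g_N\nabla_1F)\Phi}+\Big\langle\Psi,\Big(W(x_1)+\sum_{j\ge2}w_{1j}\Big)g_NF\Phi\Big\rangle\\
+\sum_{j\ge2}\Big(\lr{D_j\Psi,g_N(\nabla_jF)\Phi}-\lr{\Psi,g_N\nabla_jF\cdot D_j\Phi}\Big).
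\end{multline*}
Here $\nabla_1F=\sum_jF_j\nabla f_j$ and $\nabla_jF=-F_j\nabla f_j$. Using \eqref{test} and symmetry, we rewrite this expression as
\[
\lr{A(hg)\Psi,\Phi}+(n-1)J+E_1+\dots+E_5,
\]
where
\begin{align*}
J&:=\lr{(D_1-D_2)\Psi,(\nabla f_2)g_N\Phi}+\lr{\Psi,w_{12}f_2g_N\Phi},\\
E_1&:=\lr{D_1\Psi,(F-1)(D_Ng_N)\Phi}+\lr{\Psi,(F-1)Wg_N\Phi},\\
E_2&:=\Big\langle D_1\Psi,\sum_{j\ge2}(F_j-1)(\nabla f_j)g_N\Phi\Big\rangle,\\
E_3&:=(n-1)\lr{\Psi,w_{12}f_2(F_2-1)g_N\Phi},\\
E_4&:=(n-1)\lr{D_2\Psi,(1-F_2)(\nabla f_2)g_N\Phi},\\
E_5&:=(n-1)\lr{\Psi,g_NF_2\nabla f_2\cdot D_2\Phi}.
\end{align*}

\smallskip\noindent\textbf{Step 1}. \emph{The two-body term.}
We apply \eqref{EL} to $\xi=\overline\Psi g_N\Phi$, as a function of $x_1-x_2$ with $x_1+x_2,x_3,\dots,x_n$ fixed. After integration in the other variables,
\[
\int\big(\nabla f_2\cdot(\nabla_1-\nabla_2)\xi+w_{12}f_2\xi\big)=\int\rho_{12}\xi .
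\]
This is legitimate if $\Phi$ is smooth and compactly supported. It extends to all $\Phi\in H^1$, because for fixed $N$ every term is continuous in $\Phi\in H^1$. Since $\nabla_i=D_i+b_N(x_i)$, we get from \eqref{fb}
\[
|(n-1)J-\lr{M\Psi,\Phi}|+|E_5|\ls\int m_{12}G_1|\Psi|\Big(|D_2\Phi|+\big(1+|b_N(x_1)|+|b_N(x_2)|\big)|\Phi|\Big).
\]
If $d=3$, then $b_N$ is bounded on $\Omega$, and the right side is $\ls R^{3/8}$ by \eqref{I1}. If $d=2$, we also have to bound the terms containing $|x_i|^{-1}$, $i=1,2$. By the Schwarz inequality, the square of such a term is at most
\[
\int\frac{|\Psi|^2}{|x_1-x_2|^{3/4}|x_i|^{3/4}}\ \cdot\ R^{1/2}\int\frac{G_1^2|\Phi|^2}{|x_1-x_2|^{7/4}|x_i|^{5/4}} .
\]
The first integral is bounded, by \eqref{hardy2} with $s=3/2$. The second is bounded by \eqref{hardy2} as well: integrate first in $x_2$ if $i=1$, and first in $x_1$ if $i=2$. S, in both dimensions, the contribution of this step is $\ls R^{1/4}$.

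\smallskip\noindent\textbf{Step 2}. \emph{The terms $E_1$, $E_2$ and $E_3$.}
The functions $D_Ng_N$ and $Wg_N$ are bounded uniformly in $N$, so $|E_1|\ls n\|1-f\|_2\ls R^{1/2}$. Put
\[
Z:=\int p_{12}(1-F_2)^2G_1^2|\Phi|^2 .
\]
By the Schwarz inequality, \eqref{I3} and \eqref{fb},
\[
Z^2\ls N^{-1}\int p_{12}1_{\supp U}(x_1)(1-F_2)|\Phi|^2\ls N^{-1}R^{1/2}\int p_{12}1_{\supp U}(x_1)m_{13}|\Phi|^2 .
\]
We apply \eqref{one} in $x_3$ and then integrate in $x_1$. This gives
\begin{equation}\label{Z}
Z\ls R^{1/4}N^{-1}.
\end{equation}
By \eqref{apriori}, it follows that $|E_3|\le n\|w_{12}^{1/2}\Psi\|Z^{1/2}\ls R^{1/8}$. Expanding the square and using \eqref{I2}, we also obtain
\[
|E_2|^2\ls nZ+\int m_{12}m_{13}G_1^2|\Phi|^2\ls R^{1/4}.
\]

\smallskip\noindent\textbf{Step 3}. \emph{The term $E_4$.}
A direct use of the Schwarz inequality would lose a factor $\sqrt N$, so we symmetrize first. Let $\Xi_1:=(1-F_2)(\nabla f_2)g_N\Phi$. For $i\ge3$, let $\Xi_i$ be obtained from $\Xi_1$ by exchanging $x_1$ and $x_i$. Since $D_2\Psi$ is symmetric in $x_1,x_3,\dots,x_n$,
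\[
E_4=\Big\langle D_2\Psi,\sum_{i\ne2}\Xi_i\Big\rangle .
\]
We have $\|\Xi_i\|^2\le Z$. With $X=(x_4,\dots,x_n)$, \eqref{fb} gives
\[
N^2|\Xi_1||\Xi_3|\ls m_{12}m_{23}\big(G(x_1)^2|\Phi(x_2,x_3,X)|^2+G(x_3)^2|\Phi(x_2,x_1,X)|^2\big),
\]
and the same holds for every other pair of indices. Therefore \eqref{I2} and \eqref{Z} yield $|E_4|^2\ls nZ+R^{3/4}\ls R^{1/4}$.
\end{proof}

\section{The limit dynamics}\label{se:dyn}

Let $S_n:=K_n^{-1}$, extended by zero on the orthogonal complement of $\cQ_n$. Then $0\le S_n\le1$ and $\|S_n\Psi\|_E\le\|\Psi\|$. We say that normalized vectors $\Psi_N$ are \emph{$L$-bounded} if they lie in the spectral subspace $\{K_N\le L\}$. We put
\[
\cB_L:=\{v\in H^1_\alpha:\ \|v\|\le1,\ \|Dv\|^2\le2L\}.
\]
By Lemma \ref{core}, this set is weakly compact in $L^2$. For $L\ge1$ we fix a continuous function $0\le\chi_L\le1$ with $\chi_L(s)=1$ for $s\ge1/L$ and $\chi_L(s)=0$ for $s\le1/(2L)$.

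\begin{lemma}\label{supp}
\begin{enumerate}[label=(\roman*)]
\item $\|[A(g)^*A(g),\chi_L(S_N)]\|\to0$ for every $g\in L^2$.
\item The measure of an $L$-bounded sequence is carried by $\cB_L$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $g\in\cT_d$. Since $B$ and $B^*$ preserve the form domains, for all symmetric $\Psi,\Phi\in L^2$ we have
\[
\lr{(S_{N-1}B-BS_N)\Psi,\Phi}=N^{-1}\big(\fh_N(S_N\Psi,B^*S_{N-1}\Phi)-\fh_{N-1}(BS_N\Psi,S_{N-1}\Phi)\big).
\]
So $\|S_{N-1}B-BS_N\|\le C_R/N$ by Proposition \ref{comm}. Let $N\to\infty$ and then $R\to0$. Lemma \ref{map}-(ii) gives $\|S_{N-1}A(g)-A(g)S_N\|\to0$, and this extends to all $g\in L^2$ by density. Thus $\|[A(g)^*A(g),S_N]\|\to0$, and we conclude by approximating $\chi_L$ with polynomials.

(ii) Let $Y_1,Y_2,\ldots\in C_c^\infty(\R^d\setminus\{0\},\mathbb C^d)$ be an orthonormal basis of $L^2(\R^d,\mathbb C^d)$. Put $g_i:=D^*Y_i$, which equals $D_N^*Y_i$ for large $N$. For fixed $l$, the operator $T:=\sum_{i\le l}A(g_i)^*A(g_i)$ satisfies
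\[
\lr{\Psi,T\Psi}\le\|D_1\Psi\|^2\le\|\Psi\|_E^2 .
\]
Hence $T':=\chi_L(S_N)T\chi_L(S_N)$ has norm at most $2L$. Since $\chi_L(S_N)\Psi_N=\Psi_N$, part (i) gives
\[
\int\Big(\sum_{i\le l}|\lr{g_i,v}|^2\Big)^kd\mu=\lim\lr{\Psi_N,T^k\Psi_N}=\lim\lr{\Psi_N,(T')^k\Psi_N}\le(2L)^k .
\]
Letting $k\to\infty$ and then $l\to\infty$, we find that $\|Dv\|^2\le2L$ for $\mu$-almost every $v$.
\end{proof}

\begin{lemma}\label{loc}
Let $(\Psi_N)$ be $L$-bounded, with measure $\mu$. Let $O=(\tau\otimes1_\Omega)O'$, where $\tau$ is a finite rank operator in $x_1,\dots,x_k$ ($k\ge0$), $\Omega$ is allowed, and $O'$ is a bounded operator in $x_1,\dots,x_{k+1}$. Then
\[
\lr{\Psi_N,O\Psi_N}\to\int\lr{v^{\otimes(k+1)},Ov^{\otimes(k+1)}}\,d\mu .
\]
\end{lemma}

\begin{proof}
Let $P_l\to1$ strongly, where the $P_l$ are finite rank orthogonal projections. By \eqref{rellich} and \eqref{apriori}, $(1-P_l)1_\Omega$, acting on $x_{k+1}$, sends $\Psi_N$ to a vector whose norm tends to $0$ as $l\to\infty$, uniformly in $N$. So we may replace $O$ by $(\tau\otimes1_\Omega P_l)O'$, which has finite rank.
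\end{proof}

For $g\in\cT_d$ and $v\in\cB_L$ we put
\[
c_g(v):=\lr{hg,v}+\kappa\lr{g,|v|^2v}.
\]
This function is bounded and weakly continuous on $\cB_L$, by the compact Sobolev embedding on $\supp g$.

\begin{proposition}\label{liou}
Let $(\Psi_{N,0})$ be $L$-bounded. Along a subsequence, $(\Psi_N(t))$ has a measure $\mu_t$ for every $t$, and $\|A(g)^k\Psi_N(t)\|^2$ converges locally uniformly in $t$ for all $g\in L^2$ and $k\ge1$. For $g\in\cT_d$, with $z:=\lr{g,v}$, we have
\begin{equation}\label{mom}
\int|z|^{2k}d\mu_{t_2}-\int|z|^{2k}d\mu_{t_1}=2k\int_{t_1}^{t_2}\!\!\int\im\big(\bar z^kz^{k-1}c_g(v)\big)\,d\mu_t\,dt .
\end{equation}
\end{proposition}

\begin{proof}
Constants may now depend on $k$ and $L$. We write $\Psi=\Psi_N(t)\in D(H_N)$, and $o(1)$ denotes terms that vanish as $N\to\infty$ for fixed $R$, uniformly in $t$. We have
\[
\frac d{dt}\|B^k\Psi\|^2=2\im\fh_N\big((B^*)^kB^k\Psi,\Psi\big).
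\]
We move the factors $B^*$ to the second entry one at a time. The last term $\fh_{N-k}(B^k\Psi,B^k\Psi)$ is real. Hence Proposition \ref{comm} and Lemma \ref{map}-(i) give
\[
\frac d{dt}\|B^k\Psi\|^2=2\sum_{l=0}^{k-1}\im\big\langle(B^*)^{k-1-l}B^k\Psi,(A(hg)+M)B^l\Psi\big\rangle+O(R^{1/8}).
\]
In the terms with $A(hg)$, we replace every $B$ by $A$ at a cost $O(R^{3/8})$. By Lemma \ref{map}-(iii), each term with $M$ equals $\lr{(B^*)^{k-1}B^k\Psi,M\Psi}+o(1)$. By Lemma \ref{map}-(i),(ii),
\[
\|(B^*)^{k-1}B^k\Psi-(A^*)^{k-1}A^k\Psi\|\ls R^{7/8}+o(1),
\]
while $\|M\Psi\|\ls R^{-5/8}$. Therefore
\begin{equation}\label{der}
\frac d{dt}\|B^k\Psi\|^2=2k\im\big\langle A^k\Psi,A^{k-1}(A(hg)+M)\Psi\big\rangle+O(R^{1/8})+o(1).
\end{equation}
The right side is bounded by $C_R$, and $\|B-A(g)\|\ls R^{3/8}+o(1)$. So the functions $t\mapsto\|A(g)^k\Psi_N(t)\|^2$ are asymptotically equicontinuous. The Arzel\`a--Ascoli theorem, density in $g$ and polarization give the subsequence and the measures $\mu_t$. These are carried by $\cB_L$, by Lemma \ref{supp}.

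By symmetry,
\[
\lr{A^k\Psi,A^{k-1}M\Psi}=\kappa\big\langle\Psi,(|g\rangle\langle g|)^{\otimes k}\delta_R(x_k-x_{k+1})\Psi\big\rangle+o(1).
\]
Here $x_{k+1}$ is confined to $\Omega$. By Lemma \ref{loc}, the limit is $\kappa\int\bar z^kz^{k-1}\lr{g,(\delta_R*|v|^2)v}\,d\mu_t$. As $R\to0$, $\lr{g,(\delta_R*|v|^2)v}\to\lr{g,|v|^2v}$ boundedly on $\cB_L$, since $\cB_L$ is bounded in $L^4(\Omega)$. We integrate \eqref{der} in time, and let $N\to\infty$ and then $R\to0$. This proves \eqref{mom}.
\end{proof}

Next we identify the integral curves. This is where the two dimensions differ.

\begin{proposition}\label{uniq}
Let $v:[0,T]\to\cB_L$ be weakly continuous, and suppose that $i\frac d{dt}\lr{g,v}=c_g(v)$ for all $g\in\cT_d$. If $d=2$, then $v$ is the solution of \eqref{GP} with initial value $v(0)$. If $d=3$, then $v(0)\in H^1$ and $v$ is the solution of \eqref{GP0} with this initial value.
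\end{proposition}

\begin{proof}
Let $d=3$ and $\alpha\in\R$. We write $v=\phi+q\cg_1$, with $\phi\in L^\infty(0,T;H^1)$ and $q\in L^\infty(0,T)$. We claim that $q=0$; the argument is in the spirit of \cite{BV}. Take a radial nonincreasing $\zeta\in C_c^\infty(\R^3)$ equal to $1$ near $0$. Put $\zeta_\varepsilon:=\zeta-\zeta(\cdot/\varepsilon)\in\cT_3$, and test the equation with $\psi(t)\zeta_\varepsilon(x)$, where $\psi\in C_c^\infty(0,T)$. The linear terms stay bounded as $\varepsilon\to0$, because $\varepsilon^{-2}\int_{|x|\le C\varepsilon}|v|\ls1$. Moreover
\[
\big||v|^2v-|q|^2q\,\cg_1^3\big|\ls\cg_1^2|\phi|+|\phi|^3,
\]
which is bounded in $L^1(\R^3)$. Since $\int\zeta_\varepsilon\cg_1^3\to\infty$ and $\kappa>0$, we must have $\int\psi|q|^2q\,dt=0$. This proves the claim.

Hence for $d=3$ and every $\alpha$, $v$ is bounded in $H^1$, for all times by weak continuity. As $\cT_3$ is dense in $H^1(\R^3)$, \eqref{GP0} holds in $H^{-1}$. If $d=2$, then $|v|^2v\in L^\infty(0,T;L^2)$ and $\cT$ is a core for $-\Delta_\alpha$. In both cases $v\in L^\infty(0,T;L^4)$ satisfies the Duhamel formula.

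Let $u$ be the continuous energy solution with $u(0)=v(0)$; see \cite[Theorem 1.1]{FG} and \cite{Caz}. It is global, because mass and energy are conserved and $\kappa>0$. The local in time Strichartz estimate for the pair $(8/d,4)$ holds for $-\Delta$, and for $-\Delta_\alpha$ when $d=2$ \cite{CMY,Ya}. On an interval $I$ starting at a time where $u=v$, it gives
\[
\|u-v\|_{L^{8/d}(I,L^4)}\le C|I|^{1-d/4}\sup_I\big(\|u\|_4^2+\|v\|_4^2\big)\,\|u-v\|_{L^{8/d}(I,L^4)} .
\]
Thus $u=v$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{th2} and \ref{th3}]
Suppose first that $(\Psi_{N,0})$ is $L$-bounded, and take a subsequence as in Proposition \ref{liou}. Since $\int|\lr{u_0,v}|^2d\mu_0=1$, the measure $\mu_0$ is carried by the circle $\{e^{i\vartheta}u_0\}$.

Choose $g_1,g_2,\ldots\in\cT_d$ whose span is dense in $\cT_d$, for the test function topology of $U=g/\theta$. The coordinates $z_i:=\lr{g_i,v}$ identify $\cB_L$ with a compact subset of $\mathbb C^{\mathbb N}$. By polarization of \eqref{mom}, the continuity equation for the field $\dot z_i=-ic_{g_i}(v)$ holds against all phase invariant monomials in $z_i,\bar z_i$. For the other monomials both sides vanish, by phase invariance. By approximation, the equation holds against all smooth cylindrical functions, and $t\mapsto\mu_t$ is weakly continuous.

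By the superposition principle, the $\mu_t$, $0\le t\le T$, are the marginals of a measure on curves as in Proposition \ref{uniq}, starting on that circle. Hence $u_0$ belongs to the stated space, and $\mu_t$ is carried by $\{e^{i\vartheta}u(t)\}$. Negative times are treated in the same way. The limit does not depend on the subsequence, and $u([-T,T])$ is compact in $L^2$. Therefore $\|A(u(t))\Psi_N(t)\|\to1$ uniformly for $|t|\le T$, which is equivalent to \eqref{conv}.

For a general finite energy condensate, put $\Psi^L_N:=\chi_L(S_N)\Psi_{N,0}$. Then $\|\Psi_{N,0}-\Psi_N^L\|^2\le C/L$, with $C$ independent of $N$ and $L$. Since $0\le A(u_0)^*A(u_0)\le1$, we have $\|(1-A(u_0)^*A(u_0))\Psi_{N,0}\|\to0$. By Lemma \ref{supp}-(i), the same holds for $\Psi_N^L$. So for large $L$ the normalized vectors $\Psi^L_N$ form a $2L$-bounded condensate with profile $u_0$, and the first case applies to them. By unitarity of $e^{-itH_N}$, the upper limit in \eqref{conv} is at most $CL^{-1/2}$. We let $L\to\infty$.
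\end{proof}

\section{Existence of condensates and ground states}\label{se:gs}

We introduce the nonnegative form
\[
\fq(\Xi,\Theta):=\lr{D_1\Xi,D_1\Theta}+\frac12\sum_{j\ge2}\lr{\Xi,w_{1j}\Theta}.
\]
For $\Psi\in\cQ_N$, \eqref{gsr} gives $N^{-1}\fh_N(\Psi)=\fq(\Psi,\Psi)+\lr{\Psi,W(x_1)\Psi}$.

\begin{proposition}\label{trial}
Let $u\in H^1_\alpha(\R^2)$ or $u\in H^1(\R^3)$, with $\|u\|=1$. Then there is a finite energy condensate $(\Psi_N)$ with profile $u$ and $\limsup N^{-1}\fh_N(\Psi_N)\le\cE(u)$.
\end{proposition}

\begin{proof}
We follow the usual upper bound \cite{LSSY}, with $R=N^{-2/3}$. Let $u_N$ be the normalization of $\theta_Nu/\theta$. Then $u_N\to u$ in $L^2$, $|u_N|\le(1+o(1))|u|$ and $\|D_Nu_N\|\le(1+o(1))\|Du\|$. The inequalities of H\"older and Hardy give
\[
N\sup_y\int_{B_R(y)}|u_N|^2\ls NR^{7/4}\to0,\qquad\sigma_N:=\|m*|u_N|^2\|_\infty\to0 .
\]
Let $\Psi^{(n)}:=\prod_{i<j\le n}f(x_i-x_j)\prod_{j\le n}u_N(x_j)$. By the first limit,
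\[
\|\Psi^{(n)}-u_N\otimes\Psi^{(n-1)}\|=o(1)\|\Psi^{(n-1)}\|\qquad\text{uniformly for }n\le N .
\]
So $\Psi_N:=\Psi^{(N)}/\|\Psi^{(N)}\|$ satisfies $\lr{u,\gamma^{(1)}_{\Psi_N}u}\to1$, and the norms of $\Psi^{(N-l)}$, $0\le l\le3$, are asymptotically equal.

We expand $\fq(\Psi_N,\Psi_N)$. In each term, we bound by $1$ the remaining factors $f$ that involve the particles appearing in that term. By \eqref{fb} and Young's inequality,
\[
\fq(\Psi_N,\Psi_N)\le(1+o(1))\Big(\|D_Nu_N\|^2+\frac N2e_N(R/2)\|u_N\|_4^4+C\sigma_N+C\sigma_N^2\Big).
\]
Finally $Ne_N(R/2)\to\kappa$, and $\lr{\Psi_N,W(x_1)\Psi_N}\to\int W|u|^2$.
\end{proof}

From now on $d=2$ and $\alpha\in\R$.

\begin{proposition}\label{lower}
If $(\Psi_N)$ is $L$-bounded and has measure $\mu$, then
\[
\liminf N^{-1}\fh_N(\Psi_N)\ge\int\cE(v)\,d\mu(v).
\]
\end{proposition}

\begin{proof}
Let $g_1,\dots,g_l\in\cT$ be orthonormal for the form of $-\Delta_\alpha+\Lambda$. Put $g_i':=hg_i+\Lambda g_i$, so that $Pv:=\sum_i\lr{g_i',v}g_i$ is the corresponding orthogonal projection. For fixed small $R$, define
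\[
\Phi_i:=A(g_i')\Psi_N,\qquad\Theta_0:=\sum_ig_{i,N}(x_1)\Phi_i,\qquad\Theta:=F\Theta_0 .
\]
Then $\|\Phi_i\|_E\ls1$, and $\fq(\Theta,\Theta)\ls1$ by \eqref{add}. We claim that for $\Xi\in\{\Psi_N,\Theta\}$,
\begin{equation}\label{half}
\fq(\Xi,g_{i,N}F\Phi_i)=\Big\langle\Xi,\Big(hg_i-Wg_i+\frac12\sum_{j\ge2}\rho_{1j}g_{i,N}\Big)\Phi_i\Big\rangle+O(R^{1/8}).
\end{equation}
This is the part of the proof of Proposition \ref{comm} that involves only $D_1$. We apply \eqref{EL} in $x_1$ with $x_2$ fixed. The resulting error is $\ls\int m_{12}G_1|\Xi|(1+|x_1|^{-1})|\Phi_i|$. It is estimated as in Step 1, using \eqref{hardy2} for $\Xi$ in the variable $x_1$ only. The terms $E_1,E_2,E_3$ are estimated as in Step 2, which uses only bounds for $\|\Xi\|$ and $\fq(\Xi,\Xi)$, and the symmetry in $x_2,\dots,x_N$. There are no terms $E_4,E_5$.

Lemma \ref{map}-(ii) gives $\|\Theta-\Theta_0\|\ls R^{7/8}+o(1)$. By \eqref{fb} and \eqref{I2},
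\[
\Big\|\sum_j\rho_{1j}g_{i,N}\Phi_i\Big\|\ls R^{-5/8}+o(1).
\]
So on the right side of \eqref{half} we may replace $\Theta$ by $\Theta_0$. Now we use
\[
\fq(\Psi_N,\Psi_N)\ge2\re\fq(\Psi_N,\Theta)-\fq(\Theta,\Theta).
\]
We let $N\to\infty$ by Lemma \ref{loc}, and then $R\to0$. With $\fq_v(a,b):=\lr{Da,Db}+\frac\kappa2\int|v|^2\bar ab$, we obtain
\[
\liminf\fq(\Psi_N,\Psi_N)\ge\int\big(2\re\fq_v(v,Pv)-\fq_v(Pv,Pv)\big)\,d\mu .
\]
By Lemma \ref{core}, we can let $P\to1$ strongly in $H^1_\alpha$. Since $\mu$ is carried by $\cB_L$, the right side tends to $\int\fq_v(v,v)\,d\mu$. The term with $W$ converges by Lemma \ref{loc}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thgs}]
We minimize $\cE$ on $\{v\in H^1_\alpha:\|v\|\le1\}$; see \cite{FOR,IR} for a general study of defocusing standing waves. Since $W$ has compact support, Lemma \ref{core} shows that a minimizer exists. The minimum is negative, as one sees by testing with a small multiple of the eigenfunction of $-\Delta_\alpha$.

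We have $\cE(|v|)\le\cE(v)$, and $\cE(|v|)$ is strictly convex as a function of $|v|^2$. So all minimizers have the same modulus $Q$, which is therefore radial. It solves \eqref{stat} with $\omega\ge0$, and $\omega=0$ if $\|Q\|<1$. By the maximum principle, $Q>0$ away from the origin. The equality $\cE(|v|)=\cE(v)$ then forces every minimizer to have constant phase. Since $\cE\ge0$ on $H^1$, the charge of $Q$ is nonzero, and hence positive. Testing \eqref{stat} with $Q$ gives $\omega<\omega_\alpha$.

Suppose that $\omega=0$. Then $Q\in L^2$ is subharmonic away from the origin, so it is decreasing and $r^2Q^2\to0$ as $r=|x|\to\infty$. Thus $\Delta Q\le Q/(4r^2)$ for large $r$. Comparison with $r^{-1/2}$, which satisfies the corresponding equality, gives $Q\ge cr^{-1/2}$ for large $r$. This contradicts $Q\in L^2$. Hence $\omega>0$ and $\|Q\|=1$.

Let $E_N:=\inf\sigma(H_N)$. By Proposition \ref{trial}, $\limsup E_N/N\le\cE(Q)<0$. Let $\Psi_N$ be normalized, with $\fh_N(\Psi_N)=E_N+o(N)$. We project $\Psi_N$ on $\{H_N\le E_N+N\}$ and normalize. This changes $\Psi_N$ by $o(1)$ in norm and does not raise its energy. So we may assume that $(\Psi_N)$ is $(\Lambda+1)$-bounded. Along any subsequence having a measure $\mu$, Proposition \ref{lower} gives
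\[
\cE(Q)\le\int\cE\,d\mu\le\liminf\frac{E_N}N\le\limsup\frac{E_N}N\le\cE(Q).
\]
Hence $E_N/N\to\cE(Q)$, and $\mu$ is carried by $\{e^{i\vartheta}Q\}$. Therefore $\lr{Q,\gamma^{(1)}_{\Psi_N}Q}\to1$, which implies the convergence in trace norm for every $k$.
\end{proof}

\end{document}
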